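\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\QI}{\mathrm{QI}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

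\title[Abelian extensions of higher rank lattices]{Quasi-isometric rigidity for abelian extensions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\geq 3$, a finitely generated group quasi-isometric to $\Z^n\rtimes\SL_n(\Z)$ is commensurable with it up to a finite kernel. The same holds for $\Z^m\rtimes\Gamma$ whenever $\Gamma$ is an irreducible non-cocompact higher rank lattice acting on $\Z^m$ with no nonzero finite orbit. We also compute the quasi-isometry groups. The main tool is the vanishing of $H^1(\Gamma,V\otimes X)$, where $V$ is a finite dimensional representation of the ambient group without invariant vectors and $X$ is a representation of small exponential growth on an arbitrary Banach space. We obtain it from de la Salle's method of inducing with a loss of integrability, which we run in $L_\delta$ spaces with $\delta<1$.
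\end{abstract}

\maketitle

\section{Introduction}

A central part of Gromov's program is to determine which finitely generated groups are quasi-isometric to a given lattice in a Lie group. For semisimple groups the answer is known, see the survey \cite{Farb}. In higher rank it is due to Kleiner--Leeb \cite{KL} and Eskin--Farb \cite{EF} for cocompact lattices, and to Eskin \cite{Eskin} for non-cocompact ones. At the other end of the Levi decomposition, there are Gromov's theorem on nilpotent groups and the work of Eskin--Fisher--Whyte \cite{EFW} and Peng \cite{Peng} on solvable groups.

Much less is known when both a semisimple part and a radical are present. Kleiner and Leeb \cite{KL2} treat direct products of a nilpotent group and a symmetric space. Extensions of free groups by $\Z^m$, and their generalizations, are studied in \cite{MSW,Whyte,Margolis}. These works need a quotient with infinitely many ends, which excludes quotients with property (T). To our knowledge, the problem was open for all lattices in which a higher rank group acts nontrivially on the radical, starting with $\Z^3\rtimes\SL_3(\Z)$. We solve it here for non-cocompact lattices with abelian radical and no fixed direction.

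By a \emph{higher rank group} we mean a connected linear semisimple real Lie group all of whose simple factors have real rank $\geq 2$. Two groups are \emph{commensurable} if they have isomorphic finite index subgroups.

\begin{thm}\label{thm:rigidity}
Let $\Gamma$ be an irreducible non-cocompact lattice in a higher rank group. Let $\Gamma$ act by automorphisms on $\Z^m$, $m\geq1$, with no nonzero finite orbit, and put $\Lambda=\Z^m\rtimes\Gamma$. Every finitely generated group $\Delta$ quasi-isometric to $\Lambda$ has a finite normal subgroup $F$ such that $\Delta/F$ is commensurable with $\Lambda$.
\end{thm}

Examples include $\Z^n\rtimes\SL_n(\Z)$ and $\mathfrak{sl}_n(\Z)\rtimes\SL_n(\Z)$ for $n\geq 3$, and $\Z^{2n}\rtimes\Sp_{2n}(\Z)$ for $n\geq2$. In particular, two groups as in the theorem are quasi-isometric only if they are commensurable. The assumption on finite orbits cannot be dropped. Indeed $\Z\times\Sp_{2n}(\Z)$ is quasi-isometric to the preimage of $\Sp_{2n}(\Z)$ in the universal cover of $\Sp_{2n}(\R)$, which has property (T).

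The theorem follows from a description of the group $\QI(\Lambda)$ of self-quasi-isometries of $\Lambda$ modulo bounded distance.

\begin{thm}\label{thm:QI}
Let $\Lambda$ be as in Theorem \ref{thm:rigidity}, and let $\cN$ be the commensurator in $\GL_m(\R)$ of the image of $\Gamma$. Then $\QI(\Lambda)\simeq\R^m\rtimes\cN$. For example, for $n\geq3$,
\[\QI(\Z^n\rtimes\SL_n(\Z))\simeq\R^n\rtimes(\R^*\cdot\GL_n(\Q)).\]
\end{thm}

The group $\Lambda$ is coarsely a bundle over $\Gamma$ with fibre $V=\R^m$, and the norm on the fibre over $\gamma$ is $\|\gamma^{-1}v\|$. We shall see that quasi-isometries preserve the fibres. They therefore send constant sections to Lipschitz sections, and the difficulty is to show that every Lipschitz section is at bounded distance from a constant one. This amounts to the vanishing of $H^1(\Gamma,V\otimes\ell_\infty(\Gamma))$. Kazhdan projections do not help: $V$ has large exponential growth, and $\ell_\infty$ has trivial type. Moreover $\Gamma$ is not cocompact, so the cocycle induced to the ambient group has no reason to be integrable.

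A similar obstacle was met by de la Salle \cite{dlS} in his proof of strong property (T) for non-cocompact lattices. His idea was to stop asking for an induced representation on one Banach space. He lets the induced operators act between different $L_p$ spaces, as a \emph{two-step representation}, and controls the loss of integrability by the exponential decay of the measure of the cusps. We apply this idea with exponents so close to $0$ that cocycles of any exponential growth can be induced. Averaging is then impossible, but geometric series still converge, and this is enough for the following result. Here $\ell$ denotes the displacement of a base point in the symmetric space.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a lattice in a higher rank group $G$, and $(\tau,V)$ a finite dimensional real representation of $G$ without nonzero invariant vectors. There is $s>0$ such that
\[H^0(\Gamma,V\otimes X)=H^1(\Gamma,V\otimes X)=0\]
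for every representation $\pi$ of $\Gamma$ on a real Banach space $X$ that satisfies $\sup_\gamma e^{-s\ell(\gamma)}\|\pi(\gamma)\|<\infty$.
\end{thm}

There is no assumption on the geometry of $X$. For cocompact $\Gamma$ and unitary $\pi$, the vanishing of $H^1$ is due to Fisher and Hitchman \cite{FH}. For non-cocompact lattices and isometric representations on $L_p$ spaces, $p<\infty$, without the twist by $V$, see \cite{BBBS}. Closer to our needs, Brown, Rodriguez Hertz and Wang \cite{BRW} solve such cohomological equations in spaces of continuous functions, when $V$ has no zero weight. As they do, and as in \cite{MQ}, we first solve the equation along a split torus. We then use centralizers of singular elements, as in the proof of superrigidity \cite{Margulis}. What allows us to treat every $V$ is that we work with one nonzero weight only, and show that the corresponding solution is a polynomial.

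Theorem \ref{thm:main} is proven in Section \ref{sec:induction}. In Section \ref{sec:fibres} we show that fibres are preserved, by an argument with top dimensional cycles modelled on \cite{FM,KL,Whyte}. Theorems \ref{thm:QI} and \ref{thm:rigidity} are proven in Sections \ref{sec:QI} and \ref{sec:end}. The argument of Section \ref{sec:fibres} relies on the cusps, and we do not know whether Theorem \ref{thm:rigidity} holds for cocompact $\Gamma$.

\section{Preliminaries}

\subsection{Notation}
Let $G$ be a higher rank group with Lie algebra $\fg$. Let $\cS$ be its symmetric space, with the Killing metric and a base point $o$, and put $\ell(g)=d(o,go)$. We fix an Iwasawa decomposition $G=G_oAN$, and norm the Lie algebra $\fa$ of $A$ so that $\ell(e^a)=\|a\|$. Roots and weights are taken with respect to $\fa$. The group $\Aut(G)$ acts properly by isometries on $\cS$, with $\sigma(gp)=\sigma(g)\sigma(p)$, and $\Inn(G)$ has finite index in it.

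For a finite dimensional representation $(\tau,V)$ of $G$, we fix a $G_o$-invariant euclidean norm and put $\|v\|_{go}=\|\tau(g)^{-1}v\|$. There is $c>0$ such that
\begin{equation}\label{eq:norms}
\|v\|_p\leq e^{c\,d(p,p')}\|v\|_{p'}\quad\textrm{for all }p,p'\in\cS.
\end{equation}

For a lattice $\Gamma\subset G$, we fix a finite symmetric generating set $S$, with word length $|\cdot|$. A \emph{$K$-quasi-isometry} is a map with $K$-dense image whose multiplicative and additive constants are at most $K$. A quantity is \emph{controlled} if it is bounded in terms of $K$ and the fixed data.

\subsection{Facts on lattices}
The first two facts hold for every lattice $\Gamma$ in a higher rank group $G$.

\begin{thm}[\cite{LMR}]\label{thm:LMR}
There is $C$ such that $|\gamma|\leq C(1+\ell(\gamma))$ for all $\gamma\in\Gamma$.
\end{thm}

\begin{thm}[{Maucourant, see \cite[Theorem 5.3]{dlS}}]\label{thm:cusps}
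There are $s_0>0$ and a Borel set $\Omega$ such that $G=\bigsqcup_{\gamma\in\Gamma}\gamma\Omega$ and $\int_\Omega e^{s_0\ell(\omega)}d\omega<\infty$.
\end{thm}

We normalize the Haar measure so that $\Omega$ has measure $1$. For the remaining facts, $\Gamma$ is irreducible and not cocompact.

\begin{thm}[{\cite[Chapters VIII and IX]{Margulis}}]\label{thm:Margulis}
The group $\Gamma$ is commensurable with an arithmetic subgroup of a simply connected, almost $\Q$-simple, $\Q$-isotropic group $\bG$, with $\bG(\R)$ locally isomorphic to $G$. Every homomorphism from an arithmetic subgroup of $\bG$ to $\GL_m(\Q)$ coincides on a finite index subgroup with a $\Q$-morphism $\bG\to\GL_m$.
\end{thm}

Theorems \ref{thm:rigidity} and \ref{thm:QI} are insensitive to passing to finite index subgroups. So, except in Section \ref{sec:induction}, we assume the following:
\begin{itemize}
\item $G=\bG(\R)$, and $\Gamma$ is a torsion-free arithmetic subgroup;
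\item the action on $\Z^m$ is the restriction of a $\Q$-representation $\tau$ of $\bG$ on $V=\R^m$.
\end{itemize}
The assumption on finite orbits means that $V$ has no nonzero invariant vector. As $\bG$ is almost $\Q$-simple, $\tau$ has finite kernel.

\begin{thm}[Eskin \cite{Eskin}, see also Dru\c{t}u \cite{Drutu}]\label{thm:Eskin}
For every $K$-quasi-isometry $\psi$ of $\Gamma$, there is a unique $\sigma\in\Aut(G)$ such that $\sup_\gamma d(\psi(\gamma)o,\sigma(\gamma o))$ is finite. This supremum is controlled, and $\sigma(\Gamma)\cap\Gamma$ has finite index in $\Gamma$ and in $\sigma(\Gamma)$.
\end{thm}

We say that such a $\sigma$ commensurates $\Gamma$. By Borel's density theorem there are countably many of them.

\begin{thm}[\cite{BS}]\label{thm:BS}
The group $\Gamma$ has a finite classifying space, and its cohomological dimension is $d=\dim\cS-\mathrm{rank}_\Q\bG$. If $\bP$ is a minimal parabolic $\Q$-subgroup, then $\Gamma\cap\bP$ acts freely, properly and cocompactly on a contractible manifold of dimension $d$.
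\end{thm}

Since $d\geq3$, it follows that $\Gamma$ has a finite simplicial classifying space of dimension $d$ \cite[VIII.7]{Brown}.

\subsection{A model for $\Lambda$}
The group $\Lambda$ is a cocompact lattice in $H=V\rtimes\Gamma$. We give $H$ the word metric associated with $S$ and the unit ball of $V$, and work with $H$ instead of $\Lambda$. A bound on the distance between $(v,\gamma)$ and $(v',\gamma')$ is equivalent to a bound on both $|\gamma^{-1}\gamma'|$ and $\|v-v'\|_{\gamma o}$. The \emph{fibres} are the sets $V\times\{\gamma\}$. They are the orbits of $V$, which acts isometrically by left translations.

\section{Inducing cocycles from exponentially integrable lattices}\label{sec:induction}

In this section $\Gamma$ is any lattice in a higher rank group $G$.

\subsection{The induced spaces}
Let $\pi$ be a representation of $\Gamma$ on a Banach space $X$, with $\|\pi(\gamma)\|\leq Le^{s\ell(\gamma)}$. For $0<\delta\leq1$, let $I_\delta$ be the space of classes of Bochner measurable maps $u\colon G\to X$ such that $u(\gamma x)=\pi(\gamma)u(x)$ and
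\[\|u\|_\delta=\Big(\int_\Omega\|u(\omega)\|^\delta d\omega\Big)^{1/\delta}<\infty.\]
It is complete for the distance $\|u-u'\|_\delta^\delta$, and it increases when $\delta$ decreases. Put $I=\bigcup_{\delta>0}I_\delta$ and $R(g)u(x)=u(xg)$.

In general $R(g)$ preserves none of the spaces $I_\delta$. However, up to local convexity, $(I_\delta,I_{\delta/2},I_{\delta/4})$ is a two-step representation in the sense of \cite{dlS}.

\begin{lemma}\label{lem:two_step}
If $2s\delta\leq s_0$, there is $C$ such that, for all $g\in G$ and $u\in I_\delta$,
\begin{equation}\label{eq:two_step}
\|R(g)u\|_{\delta/2}\leq Ce^{s\ell(g)}\|u\|_\delta.
\end{equation}
If $a\in\fa$ and $\mu>s\|a\|$, then $R(e^a)-e^\mu$ is a bijection of $I$.
\end{lemma}
\begin{proof}
For $\omega\in\Omega$, write $\omega g=\gamma\omega'$ with $\gamma\in\Gamma$ and $\omega'\in\Omega$. The map $\omega\mapsto\omega'$ preserves the measure, and
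\begin{equation}\label{eq:return}
\ell(\gamma)\leq\ell(\omega)+\ell(g)+\ell(\omega').
\end{equation}
So $\|u(\omega g)\|\leq Le^{s\ell(g)}e^{s\ell(\omega)}e^{s\ell(\omega')}\|u(\omega')\|$. Raise this to the power $\delta/2$ and apply H\"older's inequality with exponents $4,4,2$. By Theorem \ref{thm:cusps}, we get \eqref{eq:two_step}.

Let $u\in I_\delta$, with $\delta$ as small as we wish. We apply \eqref{eq:two_step} only once, to $g=e^{na}$. If $R(e^a)u=e^\mu u$, this gives $e^{n\mu}\|u\|_{\delta/2}\leq Ce^{ns\|a\|}\|u\|_\delta$ for all $n\geq0$, so $u=0$. In general it shows that
\[u'=-\sum_{n\geq0}e^{-(n+1)\mu}R(e^{na})u\]
converges in $I_{\delta/2}$. As $R(e^a)$ is continuous from $I_{\delta/2}$ to $I_{\delta/4}$, we have $(R(e^a)-e^\mu)u'=u$.
\end{proof}

\subsection{Separately polynomial functions}
The price for taking $\delta<1$ is that our functions need not be locally integrable. The next lemma recovers all the lost regularity. For distributions, a more general statement is due to Antonelli and Le Donne \cite{AL}.

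\begin{lemma}\label{lem:polynomial}
Let $Z_1,\dots,Z_k$ be $\ad$-nilpotent elements generating $\fg$, and $r$ an integer. There is a finite dimensional space $\cP$ of real analytic functions on $G$, invariant under right translations, with the following property. Let $f\colon G\to\R$ be measurable. Assume that for every $i$ there are measurable functions $f_{i,j}$ such that
\begin{equation}\label{eq:polynomial}
f(x\exp(tZ_i))=f(x)+\sum_{j=1}^rt^jf_{i,j}(x)\quad\textrm{for almost every }(x,t).
\end{equation}
Then $f$ coincides almost everywhere with an element of $\cP$.
\end{lemma}
\begin{proof}
Let $G'$ be the group generated by the $\exp(\R Z_i)$. The span of the $\Ad(G')Z_i$ is stable under every $\ad Z_j$, so it is $\fg$. Choose a basis $W_l=\Ad(g_l)Z_{i_l}$ of $\fg$, with $g_l\in G'$.

\emph{Step 1: $f$ is locally essentially bounded.} The map $(t_l)\mapsto\prod_lg_l\exp(t_lZ_{i_l})g_l^{-1}$ is a local diffeomorphism at $0$. Writing the $g_l^{\pm1}$ as words, we find indices $j_1,\dots,j_q$ such that
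\[\Psi(t)=\exp(t_1Z_{j_1})\cdots\exp(t_qZ_{j_q})\]
is a submersion at some point. By analyticity it is a submersion almost everywhere. So the image $\nu$ under $\Psi$ of the Lebesgue measure on $[0,1]^q$ is absolutely continuous.

By the Remez inequality there is $\kappa>0$ such that every polynomial $P$ of degree $\leq r$ satisfies $|P(t)|\geq\kappa|P(0)|$ on at least half of $[0,1]$. Applying this $q$ times, with \eqref{eq:polynomial} and Fubini's theorem, we get for almost every $x$
\begin{equation}\label{eq:Remez}
\nu\{g:|f(xg)|\geq\kappa^q|f(x)|\}\geq2^{-q}.
\end{equation}
Let $Q\subset G$ be compact. The Haar measure of $B_M=\{y\in Q\supp(\nu):|f(y)|\geq M\}$ tends to $0$ as $M\to\infty$. So for large $M$ we have $\nu(x^{-1}B_M)<2^{-q}$ for all $x\in Q$. By \eqref{eq:Remez}, $|f|\leq\kappa^{-q}M$ almost everywhere on $Q$.

\emph{Step 2: a finite dimensional module.} Consider the left module
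\[\mathcal M=U(\fg)\Big/\sum_iU(\fg)Z_i^{r+1}.\]
Each $\ad Z_i$ is locally nilpotent on $U(\fg)$, so $Z_i$ is locally nilpotent on $\mathcal M$. The operator $\exp(tZ_i)$ is therefore defined on $\mathcal M$, and it conjugates the action of any $W\in\fg$ to that of $e^{t\ad Z_i}W$. Hence every $W_l$ is locally nilpotent on $\mathcal M$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal M$ is finite dimensional.

\emph{Step 3: conclusion.} By Step 1, $f$ is a distribution. For a test function $\chi$, the function $t\mapsto\int f(x\exp(tZ_i))\chi(x)dx$ is continuous, and by \eqref{eq:polynomial} and Lagrange interpolation it is a polynomial of degree $\leq r$. So $Z_i^{r+1}f=0$, where $\fg$ acts by left-invariant vector fields. Thus $U(\fg)f$ is a quotient of $\mathcal M$. In particular $f$ is killed by a monic polynomial in the elliptic operator $\sum_lW_l^2$, so it is analytic. It is then determined by the linear form $D\mapsto Df(1)$ on $\mathcal M$, so the functions $f$ as in the lemma form a finite dimensional space. Let $\cP$ be the $U(\fg)$-module that they generate. It is finite dimensional and stable under $\fg$, hence under right translations.
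\end{proof}

The assumption on the rank enters through the following lemma.

\begin{lemma}\label{lem:generation}
For every nonzero $\lambda\in\fa^*$, the root spaces $\fg_\alpha$ with $\alpha\notin\R\lambda$ generate $\fg$.
\end{lemma}
\begin{proof}
Their sum is normalized by $\fg_0$ and by the $\fg_\beta$ with $\beta\in\R\lambda$. So the subalgebra they generate is an ideal. It meets every simple factor, because a factor of rank $\geq2$ has a root outside $\R\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We can assume that $V$ is irreducible. We write $g\eta=\eta\circ\tau(g)^{-1}$ for the action on $V^*$, and $\langle\cdot,\cdot\rangle$ for the contraction $V^*\times(V\otimes X)\to X$. So $\langle\gamma\eta,\gamma w\rangle=\pi(\gamma)\langle\eta,w\rangle$.

As $G$ has no compact factor, $V^*$ contains a weight vector $\xi\neq0$ of weight $\lambda\neq0$. For every root $\alpha\notin\R\lambda$, choose a unit vector $a_\alpha\in\ker\alpha$ with $\lambda(a_\alpha)>0$. Fix $s$ with $0<s<\min_\alpha\lambda(a_\alpha)$.

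If $w\in V\otimes X$ is invariant, then $u(x)=\langle x\xi,w\rangle$ belongs to $I$ by Theorem \ref{thm:cusps}, and $R(e^a)u=e^{\lambda(a)}u$ for all $a$. By Lemma \ref{lem:two_step}, $u=0$. Since $G\xi$ spans $V^*$, we get $w=0$. This proves that $H^0=0$.

Now let $b\colon\Gamma\to V\otimes X$ be a cocycle. By Theorem \ref{thm:LMR}, $\|b(\gamma)\|\leq Ce^{C\ell(\gamma)}$ for some $C$. Let $\cE$ be the space of pairs $(\varphi,\eta)$, where $\eta\in V^*$ and $\varphi\colon G\to X$ is a class of Bochner measurable maps such that $\int_\Omega\|\varphi\|^\delta<\infty$ for some $\delta>0$ and
\begin{equation}\label{eq:section}
\varphi(\gamma x)=\pi(\gamma)\varphi(x)+\langle\gamma x\eta,b(\gamma)\rangle\quad\textrm{for all }\gamma\in\Gamma.
\end{equation}
By the cocycle relation, for a given $\eta$, every map on $\Omega$ has a unique extension satisfying \eqref{eq:section}.

The group $G$ acts on $\cE$ by $g(\varphi,\eta)=(R(g)\varphi,g\eta)$. Indeed \eqref{eq:section} is preserved. Moreover, with $\omega g=\gamma\omega'$ as before, \eqref{eq:return} and \eqref{eq:section} give
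\[\|\varphi(\omega g)\|\leq C_ge^{C'(\ell(\omega)+\ell(\omega'))}(1+\|\varphi(\omega')\|).\]
A small positive power of the right-hand side is integrable by Theorem \ref{thm:cusps}. We thus have an exact sequence of $G$-modules
\[0\to I\to\cE\to V^*\to0.\]

For a root $\alpha\notin\R\lambda$, let $\cE_\alpha$ and $V^*_\alpha$ be the eigenspaces of $e^{a_\alpha}$ in $\cE$ and $V^*$ for the eigenvalue $e^{\lambda(a_\alpha)}$. By Lemma \ref{lem:two_step}, the projection $\cE_\alpha\to V^*_\alpha$ is bijective. It commutes with the centralizer of $a_\alpha$.

Fix one such root $\alpha_0$, and let $\varepsilon=(\varphi,\xi)$ be the lift of $\xi$ in $\cE_{\alpha_0}$. Since $A$ centralizes $a_{\alpha_0}$, we have $e^a\varepsilon=e^{\lambda(a)}\varepsilon$ for all $a\in\fa$. Hence $\varepsilon\in\cE_\alpha$ for every $\alpha\notin\R\lambda$. If $Z\in\fg_\alpha$, then $\exp(tZ)$ centralizes $a_\alpha$. So $\exp(tZ)\varepsilon$ is the lift in $\cE_\alpha$ of $\exp(tZ)\xi$, and it is a polynomial in $t$ of degree $<\dim V$.

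By Lemmas \ref{lem:generation} and \ref{lem:polynomial}, there is a space $\cP$ as in Lemma \ref{lem:polynomial} that contains $\zeta\circ\varphi$ for every $\zeta\in X^*$. We can assume that $\varphi$ takes its values in a separable subspace. Choose countably many $\zeta$ separating the points of this subspace, and a conull set on which each $\zeta\circ\varphi$ agrees with its representative in $\cP$. This set is dense, so it contains points $x_1,\dots,x_n$ whose evaluations form a basis of $\cP^*$. If $(f_i)$ is the dual basis, then $\varphi=\sum_if_i\,\varphi(x_i)$ on this set.

It follows that $\varepsilon$ generates a finite dimensional continuous representation of $G$, made of pairs whose first component is continuous. This representation maps onto $V^*$. By complete reducibility, there is a $G$-equivariant linear section $\eta\mapsto(\varphi_\eta,\eta)$. Each $\varphi_\eta$ is continuous, so it satisfies \eqref{eq:section} for every $x$.

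Define $w\in V\otimes X$ by $\langle\eta,w\rangle=\varphi_\eta(1)$. Then $\varphi_\eta(\gamma)=\varphi_{\gamma\eta}(1)=\langle\gamma\eta,w\rangle$, and \eqref{eq:section} at $x=1$ reads
\[\langle\gamma\eta,w\rangle=\langle\gamma\eta,\gamma w\rangle+\langle\gamma\eta,b(\gamma)\rangle.\]
As $\eta$ is arbitrary, $b(\gamma)=w-\gamma w$. This proves the theorem.\qed

\begin{cor}\label{cor:sections}
Let $\Gamma$ and $(\tau,V)$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item\label{item:bounded} No nonzero vector of $V$ has a bounded $\Gamma$-orbit.
\item\label{item:straight} There is $C$ with the following property. If $F\colon\Gamma\to V$ satisfies
\[\|\tau(\gamma)^{-1}(F(\gamma\gamma_1)-F(\gamma))\|\leq1\quad\textrm{for all }\gamma\in\Gamma,\ \gamma_1\in S,\]
then there is $v\in V$ such that $\|\tau(\gamma)^{-1}(F(\gamma)-v)\|\leq C$ for all $\gamma$.
\end{enumerate}
\end{cor}
\begin{proof}
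Let $\Gamma$ act on $\ell_\infty(\Gamma)$ by right translations. If $v$ has a bounded orbit, then $\gamma\mapsto\tau(\gamma)^{-1}v$ is an invariant element of $V\otimes\ell_\infty(\Gamma)$, so $v=0$.

For \eqref{item:straight}, let $J$ be the set of all such maps $F$, and $X=\ell_\infty(J\times\Gamma)$. The formula
\[b(\gamma_1)(F,\gamma)=\tau(\gamma)^{-1}(F(\gamma\gamma_1)-F(\gamma))\]
defines a cocycle with values in $V\otimes X$. So $b(\gamma_1)=\gamma_1w-w$ for some $w$. This means that $F(\gamma)-\tau(\gamma)w(F,\gamma)$ does not depend on $\gamma$. Take $C=\sup\|w(F,\gamma)\|$.
\end{proof}

\section{Quasi-isometries preserve the fibres}\label{sec:fibres}

\begin{prop}\label{prop:fibres}
A $K$-quasi-isometry $\Phi$ of $H$ sends every fibre into a controlled neighbourhood of a fibre.
\end{prop}

Let $E$ be the universal cover of a finite simplicial classifying space of $\Gamma$ of dimension $d$, and $\widehat E=E\times V$. The group $H$ acts on $\widehat E$ by $(w,\gamma)(e,v)=(\gamma e,w+\tau(\gamma)v)$. The quotient $\Lambda\backslash\widehat E$ is a torus bundle with linear transition maps over a finite complex, hence a compact polyhedron. We lift a triangulation of it to $\widehat E$. This makes $\widehat E$ a contractible complex of dimension $n=d+m$.

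Choose a relatively compact strict fundamental domain $E_0$ for $\Gamma$ in $E$. The map sending $(e,v)\in\gamma E_0\times V$ to $(v,\gamma)$ is $H$-equivariant, and we measure distances in $\widehat E$ through it.

We regard $\Phi$ and a quasi-inverse $\Phi'$ as maps of $\widehat E$. Since $\widehat E$ is contractible and cocompact, we can make them continuous by moving them a controlled distance. Then $\Phi\Phi'$ and $\Phi'\Phi$ are properly homotopic to the identity, see \cite{DK}.

We use locally finite homology with coefficients in $\Z/2\Z$. As $\dim\widehat E=n$, a class $z$ of degree $n$ has a unique simplicial representative. Let $\supp z$ be the union of its simplices. The coefficient of a simplex is the image of $z$ in the local homology at any of its interior points. So $\supp z$ lies in every closed set that carries a singular representative of $z$. Therefore
\begin{equation}\label{eq:support}
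\supp(f_*z)\subset f(\supp z)\quad\textrm{for every proper continuous map }f.
\end{equation}

\begin{lemma}\label{lem:supports}
Let $z$ be a class of degree $n$. Then $\supp z$ is $V$-invariant, and the Hausdorff distance between $\supp(\Phi'_*z)$ and $\Phi'(\supp z)$ is controlled.
\end{lemma}
\begin{proof}
The translation by $w\in V$ is properly homotopic to the identity, through the translations by $tw$. So it fixes $z$, and the first claim follows from \eqref{eq:support}. For the second, \eqref{eq:support} gives $\supp(\Phi'_*z)\subset\Phi'(\supp z)$ and $\supp z\subset\Phi(\supp\Phi'_*z)$. Apply $\Phi'$ to the last inclusion.
\end{proof}

\begin{lemma}\label{lem:cycles}
There are nonzero classes $z_1,\dots,z_k$ of degree $n$ such that, for every $r$, the set of points at distance $\leq r$ from all the $\supp z_i$ has a finite projection to $\Gamma$.
\end{lemma}
\begin{proof}
Let $\bP$ be a minimal parabolic $\Q$-subgroup, $\Pi=\Gamma\cap\bP$ and $\widehat\Pi=\Z^m\rtimes\Pi$. By Theorem \ref{thm:BS}, $\widehat\Pi$ is the fundamental group of a closed aspherical $n$-manifold. So its classifying space $\widehat\Pi\backslash\widehat E$ carries a nonzero finite $n$-cycle modulo $2$. Let $z$ be the preimage of this cycle in $\widehat E$. The projection of $\supp z$ to $\Gamma$ lies in a bounded neighbourhood of $\Pi$.

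As $\Gamma$ is Zariski dense, $\bigcap_{\gamma\in\Gamma}\gamma\bP\gamma^{-1}$ is a normal $\Q$-subgroup of $\bG$. It is proper because $\bG$ is isotropic, so it is finite. By noetherianity, finitely many $\gamma_1,\dots,\gamma_k$ already give this intersection. Since $\Gamma$ is torsion-free, $\bigcap_i\gamma_i\Pi\gamma_i^{-1}=\{1\}$. So for any $b_1,\dots,b_k\in\Gamma$, the set $\bigcap_i\gamma_i\Pi b_i$ has at most one element. Hence only finitely many elements of $\Gamma$ lie within a given distance of all the $\gamma_i\Pi$. Take $z_i=\gamma_iz$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibres}]
Let $y\in\widehat E$, and let $\gamma\in\Gamma$ be the projection of $\Phi(y)$. The supports of the $z_i$ are nonempty and $V$-invariant. So $\Phi(y)$ is at controlled distance from each $\supp(\gamma z_i)$. By Lemma \ref{lem:supports}, $y$ is at controlled distance from each $\supp(\Phi'_*\gamma z_i)$. These sets are $V$-invariant and $V$ acts isometrically, so the same holds for every point of $Vy$.

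By Lemma \ref{lem:supports} again, $\Phi(Vy)$ lies in a controlled neighbourhood of each $\gamma\supp z_i$. By Lemma \ref{lem:cycles}, its projection to $\Gamma$ lies in a ball of controlled radius around $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:QI}}\label{sec:QI}

Every $T\in\cN$ normalizes $\tau(G)$, by Borel's density theorem. As $\tau$ has finite kernel and $\bG$ is simply connected, there is a unique $\sigma_T\in\Aut(G)$ such that $T\tau(g)=\tau(\sigma_Tg)T$ for all $g$. It commensurates $\Gamma$. We shall prove the following uniform statement.

\begin{prop}\label{prop:uniform}
For every $K$-quasi-isometry $\Phi$ of $H$ there are $T\in\cN$, $u\in V$ and a controlled constant $D$ such that, whenever $\Phi(v,\gamma)=(v',\gamma')$,
\[d(\gamma'o,\sigma_T(\gamma o))\leq D\quad\textrm{and}\quad\|v'-Tv-u\|_{\gamma'o}\leq D.\]
Moreover $D^{-1}\|v\|_p\leq\|Tv\|_{\sigma_T(p)}\leq D\|v\|_p$ for all $v\in V$ and $p\in\cS$.
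\end{prop}

Corollary \ref{cor:sections} will produce a single map $V\to V$ that approximates $\Phi$ on all the fibres. The next lemma shows that this map is affine.

\begin{lemma}\label{lem:affine}
Let $(\tau,V)$ and $(\tau',V')$ be finite dimensional representations of $G$, where $V'$ has no nonzero invariant vector. Assume that $f\colon V\to V'$ satisfies
\begin{equation}\label{eq:all_norms}
\|\tau'(\gamma)^{-1}(f(v+w)-f(v))\|\leq C(1+\|\tau(\gamma)^{-1}w\|)
\end{equation}
for all $v,w\in V$ and $\gamma\in\Gamma$. Then $f(v)=Tv+u$, with $T\in\Hom_G(V,V')$ and $u\in V'$.
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to smooth maps.} Let $M>0$. By Corollary \ref{cor:sections}\eqref{item:bounded} and the compactness of the unit sphere, there is a finite set $B\subset\Gamma$ such that $\max_{\gamma\in B}\|\tau'(\gamma)^{-1}y\|\geq M\|y\|$ for all $y\in V'$. For small $w$, \eqref{eq:all_norms} then gives $\|f(v+w)-f(v)\|\leq2C/M$. So $f$ is continuous. The convolutions of $f$ with smooth compactly supported probability densities also satisfy \eqref{eq:all_norms}, and they approximate $f$. So we can assume that $f$ is smooth.

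\emph{Step 2: constraints on the derivative.} Let $p_\mu$ and $p'_\lambda$ be the projections on the weight spaces of $V$ and $V'$. Assume that $\lambda\neq0$ and $\mu\notin[1,\infty)\lambda$. Then there is $a\in\fa$ with $\lambda(a)<\min(0,\mu(a))$.

By Poincar\'e recurrence, for almost every $x\in G$ there is a compact set $Q$ such that $xe^{na}\in\Gamma Q$ for infinitely many $n>0$. Inequality \eqref{eq:all_norms} holds for these elements in place of $\gamma$, with a constant depending on $Q$. For $w\in\tau(x)V_\mu$, it gives
\[e^{-n\lambda(a)}\|p'_\lambda\tau'(x)^{-1}(f(v+w)-f(v))\|=O(1+e^{-n\mu(a)})\]
along these $n$. So the norm on the left is zero. Differentiating in $w$, we see that $T=Df(v)$ satisfies
\begin{equation}\label{eq:constraint}
p'_\lambda\,\tau'(x)^{-1}T\tau(x)\,p_\mu=0\quad\textrm{if }\lambda\neq0\textrm{ and }\mu\notin[1,\infty)\lambda.
\end{equation}
This holds for almost every $x$, hence for every $x$ by continuity.

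\emph{Step 3: the derivative is equivariant.} The maps $T$ that satisfy \eqref{eq:constraint} for all $x$ form a $G$-submodule of $\Hom(V,V')$. Suppose that $G$ acts nontrivially on it. Then it contains an $N$-invariant weight vector $T\neq0$, whose weight $\nu$ is dominant and nonzero.

The image of $T$ is $AN$-invariant, so it contains a nonzero $N$-invariant weight vector. Its weight $\lambda$ is dominant. It is nonzero, because a vector fixed by $AN$ is fixed by $G$. As $T$ maps $V_\mu$ into $V'_{\mu+\nu}$, we have $p'_\lambda Tp_{\lambda-\nu}\neq0$. By \eqref{eq:constraint}, $\lambda-\nu=c\lambda$ with $c\geq1$. So $\nu=(1-c)\lambda$, which is impossible for two nonzero dominant weights. Hence $Df(v)\in\Hom_G(V,V')$ for all $v$.

\emph{Step 4: the derivative is constant.} The bilinear map $\beta=D^2f(v)$ is symmetric and equivariant in one variable, hence in each variable separately. Computing $\beta(\tau(g)w,\tau(h)w')$ in two ways, we get $\tau'(gh)\beta(w,w')=\tau'(hg)\beta(w,w')$. As $G$ is perfect, $\beta(w,w')$ is invariant, so it is zero.
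\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
Write $\Phi(v,\gamma)=(F(v,\gamma),\psi_v(\gamma))$ and $\psi=\psi_0$. Composing $\Phi$ with a left translation by an element of $\Gamma$, we can assume that $\psi(1)=1$. By Proposition \ref{prop:fibres}, every $\psi_v$ is at controlled distance from $\psi$. The same holds for a quasi-inverse of $\Phi$, so $\psi$ is a quasi-isometry of $\Gamma$ with controlled constants.

Let $\sigma$ be given by Theorem \ref{thm:Eskin}, and put $\tau'=\tau\circ\sigma$. The distance $d(o,\sigma(o))$ is controlled. By \eqref{eq:norms}, the norms $\|\cdot\|_{\psi_v(\gamma)o}$ and $\|\tau'(\gamma)^{-1}\cdot\|$ are therefore equivalent, with a controlled constant. Moreover $\tau'$ is conjugate, by an operator with controlled norm and controlled inverse, to one of finitely many representations $\tau\circ\sigma_j$. So the constant of Corollary \ref{cor:sections} for $\tau'$ is controlled.

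For $\gamma_1\in S$, the points $(v,\gamma)$ and $(v,\gamma\gamma_1)$ are adjacent. Hence
\[\|\tau'(\gamma)^{-1}(F(v,\gamma\gamma_1)-F(v,\gamma))\|\]
is controlled. By Corollary \ref{cor:sections}\eqref{item:straight}, for every $v$ there is $f(v)\in V$ such that
\begin{equation}\label{eq:straightened}
\sup_\gamma\|\tau'(\gamma)^{-1}(F(v,\gamma)-f(v))\|\quad\textrm{is controlled.}
\end{equation}

If $\|\tau(\gamma)^{-1}w\|\leq1$, the points $(v,\gamma)$ and $(v+w,\gamma)$ are adjacent. By \eqref{eq:straightened}, $\|\tau'(\gamma)^{-1}(f(v+w)-f(v))\|$ is then controlled. Cutting an arbitrary $w$ into equal pieces, we obtain \eqref{eq:all_norms} with a controlled $C$. By Lemma \ref{lem:affine}, $f(v)=Tv+u$ with $T\tau(g)=\tau(\sigma g)T$, and $\|T\|$ is controlled.

If $\|Tw\|\leq1$, the distance between $\Phi(w,1)$ and $\Phi(0,1)$ is controlled, and so is $\|w\|$. Thus $T$ is invertible and $\|T^{-1}\|$ is controlled. It follows that $T\in\cN$ and $\sigma_T=\sigma$. The first assertion now follows from Theorem \ref{thm:Eskin} and \eqref{eq:straightened}. We have proven the second for $p=o$, and it extends to all $p$ by the equivariance of $T$.
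\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QI}]
Let $(u,T)\in V\rtimes\cN$. As $\sigma_T$ commensurates $\Gamma$, there is a quasi-isometry $\psi$ of $\Gamma$ such that $d(\psi(\gamma)o,\sigma_T(\gamma o))$ is bounded. By equivariance, $\|Tv\|_{\sigma_T(p)}/\|v\|_p$ is bounded above and below. So the map
\[(v,\gamma)\mapsto(Tv+u,\psi(\gamma))\]
is coarsely Lipschitz. This construction respects composition up to bounded distance, so it defines a homomorphism $V\rtimes\cN\to\QI(H)$. It is onto by Proposition \ref{prop:uniform}.

If $(u,T)$ is in the kernel, then $Tv+u-v$ has a bounded $\Gamma$-orbit for every $v$. By Corollary \ref{cor:sections}\eqref{item:bounded}, $T=1$ and $u=0$.
\end{proof}

\section{End of proof of Theorem \ref{thm:rigidity}}\label{sec:end}

Let $\Delta$ be a finitely generated group quasi-isometric to $H$. Its left translations give $K$-quasi-isometries $\Phi_\delta$ of $H$, with $K$ independent of $\delta\in\Delta$, and the map $\delta\mapsto\Phi_\delta(0,1)$ is a quasi-isometry. By Theorem \ref{thm:QI} we get a homomorphism
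\[\Delta\to V\rtimes\cN,\qquad\delta\mapsto(u_\delta,T_\delta).\]
Put $\sigma_\delta=\sigma_{T_\delta}$. Proposition \ref{prop:uniform} holds with the same $D$ for all $\delta$. In particular,
\begin{equation}\label{eq:proper}
\{\delta:d(\sigma_\delta(o),o)\leq r,\ \|u_\delta\|\leq r\}\quad\textrm{is finite for every }r.
\end{equation}
So the homomorphism has a finite kernel $F$. We replace $\Delta$ by $\Delta/F$, and view it as a group of affine maps of $V$.

\begin{lemma}\label{lem:base}
The group $\overline\Delta=\{\sigma_\delta:\delta\in\Delta\}$ intersects $\Inn(\Gamma)$ in a subgroup that has finite index in both.
\end{lemma}
\begin{proof}
There is $D'$ such that $\overline\Delta$ is contained in the set $\Sigma$ of all $\sigma\in\Aut(G)$ for which the Hausdorff distance between $\sigma(\Gamma o)$ and $\Gamma o$ is at most $D'$. The set $\Sigma$ is closed, and invariant under right multiplication by $\Inn(\Gamma)$. By Theorem \ref{thm:LMR}, each of its elements induces a quasi-isometry of $\Gamma$. So it commensurates $\Gamma$, by Theorem \ref{thm:Eskin}. Hence $\Sigma$ is countable. The closure of $\overline\Delta$ is then a countable Lie group, so $\overline\Delta$ is discrete.

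The points $\Phi_\delta(0,1)$ are coarsely dense in $H$, so $\Inn(\Gamma)\subset\overline\Delta Q$ for some compact set $Q$. Therefore the closure of the $\Gamma$-orbit of the base point in $\overline\Delta\backslash\Aut(G)$ is compact. It lies in the image of $\Sigma$, so it is countable. A minimal closed invariant subset of it has an isolated point by Baire's theorem, so it is finite.

We thus find $\sigma\in\Sigma$ such that $\overline\Delta$ contains a finite index subgroup of $\sigma\Inn(\Gamma)\sigma^{-1}$, and hence of $\Inn(\Gamma)$. Finally, a lattice has finite index in every discrete subgroup that contains it.
\end{proof}

We pass to a finite index subgroup of $\Delta$ on which $\sigma_\delta=\Inn(\gamma_\delta)$ with $\gamma_\delta\in\Gamma$. Since $\Gamma$ is torsion-free, $\gamma_\delta$ is unique, and $\delta\mapsto\gamma_\delta$ is a homomorphism with image of finite index. We have
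\[T_\delta=\tau(\gamma_\delta)z_\delta,\]
where $z_\delta$ commutes with $\tau(G)$. So $z$ is a homomorphism. Its image is bounded, by the last assertion of Proposition \ref{prop:uniform}.

\subsection*{The translation subgroup}
Let $\Delta_0$ be the kernel of $\delta\mapsto\gamma_\delta$. It acts on $V$ by $v\mapsto z_\delta v+u_\delta$, hence by isometries for a suitable euclidean norm. The action is proper by \eqref{eq:proper}.

It is also cocompact. Indeed, given $v\in V$, choose $\delta$ such that $\Phi_\delta(0,1)$ is at uniformly bounded distance from $(v,1)$. Then $\|u_\delta-v\|$ is uniformly bounded and $\gamma_\delta$ lies in a fixed finite set. So $\delta=\delta_0\delta_1$, with $\delta_0\in\Delta_0$ and $\delta_1$ in a fixed finite set. As $u_\delta=z_{\delta_0}u_{\delta_1}+u_{\delta_0}$, the norm $\|u_{\delta_0}-v\|$ is uniformly bounded.

By Bieberbach's theorem, the translations in $\Delta_0$ form a lattice $L\subset V$. They are all the translations in $\Delta$, so $T_\delta\in\GL(L)$ for every $\delta$.

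\subsection*{The linear part}
The group $\{T_\delta:\delta\in\Delta_0\}$ is bounded in $\GL(L)$, so it is finite. Replace $\Delta$ by the preimage of a torsion-free finite index subgroup of $\GL(L)$. Then $\Delta_0=L$, and $T_\delta$ depends only on $\gamma_\delta$.

By Theorem \ref{thm:Margulis}, after passing again to a finite index subgroup containing $L$, we have $T_\delta=\tau''(\gamma_\delta)$ for an algebraic representation $\tau''$ of $\bG$. The map $g\mapsto\tau(g)^{-1}\tau''(g)$ is multiplicative on a Zariski dense subgroup, so it is a representation of $G$. It is bounded on a lattice, so it is trivial by Corollary \ref{cor:sections}\eqref{item:bounded}. Thus $T_\delta=\tau(\gamma_\delta)$, and $\Delta/L$ is a finite index subgroup $\Gamma_1$ of $\Gamma$.

\subsection*{Splitting the extension}
The group $\Gamma_1$ acts affinely on the torus $V/L$, with translation part a cocycle $c$. The cocycles $\Gamma_1\to V/L$ form a closed subgroup of a finite dimensional torus. Its identity component is the image of the space of cocycles $\Gamma_1\to V$. By Theorem \ref{thm:main} with $X=\R$, these are coboundaries.

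So there are $k\geq1$ and $y\in V/L$ such that $kc(\gamma)=y-\tau(\gamma)y$ for all $\gamma\in\Gamma_1$. The finite set $\{x\in V/L:kx=y\}$ is invariant under the affine action. Let $\Gamma_2$ be the stabilizer of one of its points, and move the origin of $V$ to a lift of this point. The preimage of $\Gamma_2$ in $\Delta$ is then $L\rtimes\Gamma_2$, and it has finite index in $\Delta$.

Finally, the $\Gamma_2$-modules $\Q^m$ and $L\otimes\Q$ both become isomorphic to $V$ over $\R$. Rational intertwiners are dense among real ones, so these modules are isomorphic over $\Q$. Hence $\Z^m\rtimes\Gamma_2$ embeds with finite index in $L\rtimes\Gamma_2$. This proves Theorem \ref{thm:rigidity}.\qed

\end{document}
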